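# The condensation time of a supersaturated lattice gas under Kawasaki dynamics in infinite volume

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the two-dimensional Ising lattice gas under Kawasaki dynamics, with exclusion and binding energy $-U$ everywhere, on $\mathbb Z^2$ or on a torus of superexponential volume. The density is $e^{-\Delta\beta}$ with $\Delta\in(U,2U)$, and $\beta\to\infty$. Let $\Gamma$ be the energy of the critical droplet. We prove that the supersaturated vapour is intact up to time $e^{(\Gamma/3-U)\beta}$ and exhausted after time $e^{(\Gamma/2+C_*U)\beta}$: at most later times, only a vanishing fraction of the particles is free. The constant $C_*$ is absolute, whereas $\Gamma\sim U^2/(2U-\Delta)$ as $\Delta\uparrow2U$. The exponent $\Gamma/2$ is the one predicted by nucleation followed by diffusion-limited growth, and the upper bound holds for every translation-invariant initial law of this density. The proof makes no assumption on the shape of the droplets. Its main ingredients are a lower bound on the nucleation rate out of equilibrium and a free energy inequality localized at the diffusive scale.

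*AMS 2020 subject classifications.* 60K35; 82C20; 82C22; 82C26.

## 1. Introduction

**Background.** A supersaturated vapour condenses in two stages. First a rare fluctuation builds a critical droplet. Then supercritical droplets grow and drain the gas around them. In a small container the first stage sets the time scale. In a very large one some droplet appears almost at once, and the lifetime of the vapour depends both on the birth of new droplets and on the growth of old ones. For a conservative dynamics the two effects are coupled, because each droplet changes the gas in which the next ones must form.

**The lattice gas in infinite volume.** We consider Kawasaki dynamics on a torus $\Lambda^\beta$ with $\frac1\beta\log|\Lambda^\beta|\to\infty$, or on $\mathbb Z^2$. This is the isotropic case of the model that motivates the work of Baldassarri and Nardi [1]. They analyze a simplified version, in which particles interact only inside a fixed box and the transition takes a time of order $e^{\Gamma\beta}$. They leave open the full model, whose decay should be driven by many distant droplets.

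**Goals.** Droplets are born at rate about $e^{-\Gamma\beta}$ per site. By time $t$ a droplet should have drained a region of area at least of order $t$, since particles diffuse towards it. So the vapour should be gone once $e^{-\Gamma\beta}t^2\gg1$. Theorem 4.2 proves this prediction, up to an absolute additive constant in the exponent. Together with the simpler Theorem 4.1, it places the exponent of the lifetime between $\Gamma/3-U$ and $\Gamma/2+C_*U$. We do not determine the exact exponent; see Remark 4.4.

The proof of the upper bound has four steps.

1. Wherever vapour meets liquid or has a non-uniform density, free energy is dissipated.
2. The total dissipation is bounded. So a vapour that is still present at a late time is close to equilibrium in very large boxes.
3. This closeness is much too weak to control events as rare as nucleation directly. We show that droplets are nevertheless born at the expected rate.
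4. Such a droplet survives up to the diffusive time of the box, because it dissipates more free energy than its surroundings can supply.

A box cannot be free of liquid often, produce droplets often, and keep them for a long time. This gives the bound.

**Literature.** The local and simplified models were introduced by den Hollander, Olivieri and Scoppola [16]. Their critical droplets and sharp asymptotics were studied in [5], and anisotropic versions in [19, 1]. For the full model in exponentially large volumes, Bovier, den Hollander and Spitoni [6] computed the mean nucleation time from a particular initial distribution.

The closest work is the series [13, 2, 3] by Baldassarri, Gaudillière, den Hollander, Nardi, Olivieri and Scoppola. In a volume $e^{\Theta\beta}$ with $\Delta<\Theta<\Gamma-(2\Delta-U)$, they show that the first supercritical droplet appears at time $e^{(\Gamma-\Theta+o(1))\beta}$, and they follow it up to a size $o(\log\beta)$. The subsequent depletion of the gas is stated as an open problem in [2, Remark 1.3] and in the conclusion of [3]. The exhaustion of a vapour has been studied by formal asymptotics of mean-field equations, for instance in [11].

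**State of the art.** For Glauber dynamics the infinite-volume lifetime is known from the work of Dehghanpour and Schonmann [9], Schonmann and Shlosman [20], and Cerf and Manzo [8]. These proofs use monotonicity, which Kawasaki dynamics lacks. We know of no earlier volume-independent upper bound of the present kind in the conservative case.

We adapt several known ideas. Theorem 4.1 combines the space-time cone argument of [9, 20] with the stationarity argument used in [3]. The passage through quasi-squares in Section 8.3 follows the picture of [16, 2]. Lemmas 6.2 and 6.3 are versions of the moving particle lemma and the two-block estimate [7, 15], and the functional in Section 8.1 is modelled on that of [4]. The study of entropy in nested boxes goes back to Holley and Stroock [17], and Lemma 8.2 is an entropy analogue of the cutoff estimate of [18]. Propositions 3.1 and 3.2 are elementary forms of variational arguments of Donsker and Varadhan [10].

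**Outline.** Section 2 defines the model. Section 3 states two facts about reversible chains, which are proved in Section 5. The main results are in Section 4. Section 6 develops the tools for the lattice gas and states one proposition for each step above. Section 7 deduces the main theorems, and Section 8 proves the four propositions. Appendix A treats a single droplet in the empty plane.

## 2. Definition of the model

### 2.1 The lattice gas

Let $\Lambda=\Lambda^\beta$ be a square torus with $\frac1\beta\log|\Lambda|\to\infty$. We identify $\eta\in\{0,1\}^\Lambda$ with its set of particles and put
$$H(\eta)=-U\sum_{\{x,y\}\text{ bond}}\eta(x)\eta(y)+\Delta\sum_x\eta(x),\qquad U<\Delta<2U .$$
A *cluster* is a nearest-neighbour connected component of $\eta$. A particle or a vacant site is *free* if it has no occupied neighbour. Set
$$\rho=e^{-\Delta\beta},\qquad \varepsilon=2U-\Delta,\qquad \ell_c=\lfloor U/\varepsilon\rfloor+1,\qquad n_c=\ell_c(\ell_c-1)+1 .$$
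The energy of the critical droplet is
$$\Gamma=\Gamma(\Delta)=2U(\ell_c+1)-\varepsilon(n_c+1).$$

### 2.2 Kawasaki dynamics

For a bond $b$, let $\eta^b$ be obtained from $\eta$ by exchanging the values at the ends of $b$. This exchange occurs at rate
$$c_b(\eta)=e^{-\beta[H(\eta^b)-H(\eta)]_+}.$$
The rates do not depend on $\Delta$. In a *closed box*, the exterior is empty and only bonds inside the box are used.

We write SES for a quantity that is $O(e^{-A\beta})$ for every $A$. We construct the dynamics from rate-one clocks on the bonds, and use the resulting *finite speed of propagation*: outside an event of SES probability, the state of a site up to time $t$ depends only on the initial condition and the clocks within distance $O(t+\beta^2)$.

### 2.3 The metastable vapour

Let $\mathcal R_n$ be the set of configurations whose clusters have at most $n$ particles. The *metastable vapour* $\mu_{\mathcal R}$ is the probability measure on $\mathcal R_{n_c}$ proportional to $e^{-\beta H}$. Every cluster allowed in $\mathcal R_{n_c}$, other than a single particle, has energy at least $2\Delta-U>\Delta$ (see Section 6.1). Hence the density of particles and the density of free particles under $\mu_{\mathcal R}$ are both $\rho(1+o(1))$. We measure the remaining vapour by
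$$\mathrm{vap}(t)=\rho^{-1}\,\mathbb P(\text{the origin holds a free particle at time }t).$$

## 3. Model-independent definitions and results

### 3.1 Definitions

Consider a Markov chain on a finite set, with rates $c(\xi,\xi')$, semigroup $P_t$, and a reversible measure $\pi$ that need not be normalized.

**1. Flux.** For a set $\mathcal W$, put
$$\mathrm{Fl}(\mathcal W)=\sum_{\xi\in\mathcal W,\ \xi'\notin\mathcal W}\pi(\xi)c(\xi,\xi')=\mathrm{Fl}(\mathcal W^c).$$

**2. Conditioned evolutions.** A *constraint* $\mathbf S$ is an event of positive probability that requires the chain to lie in given sets during finitely many closed subintervals of $[0,t_*]$. Single times are allowed. Under $\mathbb P(\cdot\mid\mathbf S)$, let $\nu_t$ be the law at time $t$, and let $j_t(\xi,\xi')\,dt$ be the mean number of jumps from $\xi$ to $\xi'$.

By the Markov property, these are built from products of solutions of the forward and backward equations. So they are piecewise analytic. Apart from finitely many times, $j_t(\xi,\xi')=0$ unless $\nu_t(\xi)\nu_t(\xi')>0$. The *cost* of the constraint is
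$$\mathcal L(t)=\sum_{\xi\ne\xi'}\psi\big(j_t(\xi,\xi')\,\big|\,\nu_t(\xi)c(\xi,\xi')\big),\qquad \psi(j|a)=j\log\frac ja-j+a .$$
The function $\psi$ is jointly convex and homogeneous, and
$$\psi(j|a)=\sup_g\,[\,jg-a(e^g-1)\,]\ \ge\ (\sqrt j-\sqrt a)^2. \tag{3.1}$$

### 3.2 Results

**Proposition 3.1.** *Let $f>0$ satisfy $P_\tau f\le e^{\sigma\tau}f$. Then for every set $\mathcal W$,*
$$\sum_{\xi\in\mathcal W,\ \xi'\notin\mathcal W}\pi(\xi)P_\tau(\xi,\xi')\frac{f(\xi')}{f(\xi)}\le\tau\,\mathrm{Fl}(\mathcal W)+(e^{\sigma\tau}-1)\pi(\mathcal W).$$

This transfers a lower bound on $f$ from the outside of $\mathcal W$ to its inside, however small $\pi(\mathcal W)$ is.

**Proposition 3.2.** *Every constraint satisfies $\int_0^{t_*}\mathcal L(t)\,dt\le-\log\mathbb P(\mathbf S)$.*

## 4. Main results

**Theorem 4.1 (Survival of the vapour).** *If the initial law is $\mu_{\mathcal R}$, then*
$$\lim_{\beta\to\infty}\ \sup_{t\le e^{(\Gamma/3-U)\beta}}|\mathrm{vap}(t)-1|=0 .$$

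**Theorem 4.2 (Exhaustion of the vapour).** *There is an absolute constant $C_*$ with the following property. Let $\Delta\in(U,2U)$, and let the initial law be translation invariant with density at most $\rho\,e^{\beta U/20}$, for instance $\mu_{\mathcal R}$ or the Bernoulli measure of density $\rho$. Then*
$$\lim_{\beta\to\infty}\ \sup_{T\ge e^{(\Gamma/2+C_*U)\beta}}\ \frac1T\int_T^{2T}\mathrm{vap}(t)\,dt=0 .$$

The proofs are in Sections 7.1 and 7.3. Both theorems also hold on $\mathbb Z^2$. Indeed, $|\Lambda^\beta|$ may grow arbitrarily fast, and every translation-invariant law on $\mathbb Z^2$ is a local limit of translation-invariant laws on tori with the same density. On $\mathbb Z^2$, $\mu_{\mathcal R}$ means a local limit of the torus measures.

Applying Theorem 4.2 with a larger parameter bounds the later decay of the vapour.

**Corollary 4.3.** *Let $\varepsilon\le U/20$ and $\Delta\le\Delta'<2U$, and start from $\mu_{\mathcal R}$. If $T\ge e^{(\Gamma(\Delta')/2+C_*U)\beta}$, then the density of free particles, averaged over $[T,2T]$, is $o(e^{-\Delta'\beta})$.*

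**Remark 4.4.** We have not optimized $C_*$, so the results are of most interest when $\varepsilon\ll U$, the regime of [1]. In that regime the vapour disappears long before the time $e^{\Gamma\beta}$ at which the simplified model nucleates.

The gap between the two exponents reflects a question about growth that we do not settle. The value $\Gamma/2$ corresponds to a drained region whose radius grows like $\sqrt t$. The value $\Gamma/3$ corresponds to linear growth, which dendritic droplets might achieve. We also do not treat anisotropic interactions, and we do not remove the time average in Theorem 4.2.

## 5. Proof of the model-independent propositions

**Proof of Proposition 3.1.** By assumption,
$$\sum_{\xi\in\mathcal W}\sum_{\xi'}\pi(\xi)P_\tau(\xi,\xi')\frac{f(\xi')}{f(\xi)}\le e^{\sigma\tau}\pi(\mathcal W).$$
By reversibility and $x+x^{-1}\ge2$, the terms with $\xi'\in\mathcal W$ add up to at least $\sum_{\xi,\xi'\in\mathcal W}\pi(\xi)P_\tau(\xi,\xi')$. By stationarity this is at least $\pi(\mathcal W)-\tau\,\mathrm{Fl}(\mathcal W)$. ∎

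**Proof of Proposition 3.2.** For a bounded deterministic function $g_t(\xi,\xi')$, let
$$M=\sum_{\text{jumps}}g_t(\xi_{t-},\xi_t)-\int_0^{t_*}\sum_{\xi'}c(\xi_t,\xi')\big(e^{g_t(\xi_t,\xi')}-1\big)dt .$$
Then $\mathbb E e^M=1$, so Jensen's inequality gives $\mathbb E(M\mid\mathbf S)\le-\log\mathbb P(\mathbf S)$. Optimize over $g$ and use (3.1). ∎

## 6. Useful model-dependent definitions and tools

From now on $U=1$, $\beta$ is large, and $\lambda=\lceil e^\beta\rceil$. Distances are in the sup norm, and $B(x,r)$ is the box of radius $r$ around $x$. We write $X\lesssim Y$ for $X\le e^{o(\beta)}Y$.

The order of the constants matters.

- $C$ denotes absolute constants.
- $\kappa$ is an integer, large compared with all the constants $C$.
- $C'$ denotes constants that depend only on $\kappa$.
- $\varepsilon_0$ is small in terms of $\kappa$.
- $c$ and $K$ may depend on all fixed parameters, including $\Delta$, but not on $\beta$.

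Factors $K$ and powers of $\beta$ are absorbed into $e^{C\beta}$. We assume $\varepsilon\le\varepsilon_0$, except in item 1 below, in Lemma 6.1, and in Sections 7.1 and 7.3. Thus $\ell_c$ and $\Gamma$ are large compared with $\kappa$ and $C'$.

Fix an activity $u=e^{-(\Delta+o(1))\beta}$, and put $\pi(\eta)=(u/\rho)^{|\eta|}e^{-\beta H(\eta)}$. This measure is reversible. Let $d(y,\eta)$ be the number of occupied neighbours of $y$. For an event $\mathcal E$, let $\mathcal E^{[i]}$ be the set of configurations that differ from some element of $\mathcal E$ in at most $i$ sites.

### 6.1 Definitions

**1. Quasi-squares.** A finite set with $m$ particles and $2s$ boundary bonds has energy $s-\varepsilon m$. Its two projections show that $m\le n_s:=\lfloor s^2/4\rfloor$. Equality holds for the $\lfloor s/2\rfloor\times\lceil s/2\rceil$ rectangle $A_s$. Put
$$E_s=s-\varepsilon n_s,\qquad \Gamma_s=E_s+E_3 .$$
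Then $E_2=\Delta$ and $E_3=2\Delta-1$. The sequence $n_s$ is convex, and $E_s$ is concave with a maximum at $s=2\ell_c-1$. So $\Gamma=\max_s\Gamma_s$ and $n_c=n_{2\ell_c-1}+1$. When $\varepsilon$ is small,
$$E_s\ge\max(s/5,E_3)\quad(3\le s\le3\ell_c),\qquad \Gamma-E_{3\ell_c}\ge\ell_c/5. \tag{6.1}$$

**2. Vapour and liquid.** A cluster is *small* if it fits in a square of side $\ell_c-1$. Particles in the other clusters are *liquid*. Since $\varepsilon(\ell_c-1)\le1$, the energy of a small cluster is at least its longer side.

Remove the particles of a small cluster $A$ row by row, in lexicographic order. Each has at most two neighbours when it is removed, and the last one of a row has at most one. So every intermediate set $A'$ satisfies
$$H(A')\le H(A)+1. \tag{6.2}$$

Let $\mu_u$ be $\pi$ conditioned on the absence of liquid. Let $\omega_x$ be the small cluster whose first site is $x$, or $\emptyset$ if there is none. Under $\mu_u$ these variables have a hard-core interaction of range $K$, and $\mu_u(\omega_x\ne\emptyset\mid\text{the rest})\le2u$. Hence Dobrushin's condition holds [14, Chapter 8], and it gives the following.

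> **(M)** Under any admissible conditioning of the variables $\omega_x$, changing the conditioning at distance at least $r$ from a set $N$ changes the law of $\omega_N$ by at most $K|N|e^{-cr}$ in total variation.

**3. Dissipation.** For a law $\nu$ on configurations in a region that contains a neighbourhood of the bond $b$, put
$$D_b(\nu)=\frac12\sum_\eta\Big(\sqrt{\nu(\eta)c_b(\eta)}-\sqrt{\nu(\eta^b)c_b(\eta^b)}\Big)^2,\qquad D(S)=\sum_{b\subset S}D_b(\nu).$$
This quantity is convex in $\nu$ and decreases when we take marginals.

Along the dynamics, $\sum\nu_t\log(\nu_t/\pi)$ has derivative at most $-2D(\Lambda)$, and its range has length at most $C\beta|\Lambda|$. So for a translation-invariant initial law,
$$\int_0^\infty\max_bD_b(\nu_t)\,dt\le C\beta. \tag{6.3}$$

**4. Cells.** The *cell* of $x$ is $Z_x=B(x,R)$, where $R=\lambda^{10}$. Let $V=|Z_x|$. Let $v_x$ and $\varrho_x$ be the numbers of free particles and of all particles in $Z_x$, divided by $uV$. They change by $o(1)$ when $x$ moves one step. Put $\vartheta_0=1/(100\Gamma)$ and $\vartheta=3^{-\Gamma}\vartheta_0/2$. A site $x$ is

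- *dilute* if $Z_x$ holds at most $e^{-\beta/4}V$ particles;
- *humid* if it is dilute and $v_x\in[\frac14,4]$;
- *normal* if it is humid, $Z_x$ contains no liquid, and $\varrho_x-v_x\le\vartheta$;
- *$k$-disturbed* if it is humid, $v_x\in[\frac13,3]$, and some $y\in B(x,\lambda^k)$ is not normal or has $|v_y-v_x|>3^k\vartheta$.

Let $\gamma_{xy}$ be the path from $x$ to $y$ that runs first horizontally and then vertically. The pair $(x,y)$ is *unbalanced* if both sites are normal, $|v_x-v_y|\ge\vartheta/2$, and $\gamma_{xy}$ contains no liquid.

### 6.2 Useful lemmas

**Lemma 6.1.** *Let $B$ be the torus or a closed box.*

*(a) If $s\ge3$ and $E_j\ge E_3$ for $3\le j\le s$, then $\mathrm{Fl}(\mathcal R_{n_s+1})\lesssim|B|\,\pi(\mathcal R_{n_s+1})\,e^{-\beta\Gamma_s}$.*

*(b) The set $\mathcal V$ of configurations without liquid satisfies $\mathrm{Fl}(\mathcal V)\lesssim|B|\,\pi(\mathcal V)\,e^{-\beta(\ell_c-1)}$.*

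**Proof.** A jump out of the set involves the cluster of the moving particle and the clusters next to its target. There are at most $K|B|$ choices for these clusters, and removing them leaves a configuration in the set. So it suffices to bound their total energy from below. In (b), their longer sides add up to at least $\ell_c-1$, which gives the claim.

In (a), they contain at least $n_s+2$ particles. So there are at least two of them, and each has energy at least $\Delta$. If one has $n_s+1$ particles, its energy is at least $E_s+\Delta-1$, and we are done.

Otherwise, let $s_i\le s$ be the least integer such that the $i$-th cluster has at most $n_{s_i}$ particles. That cluster has energy at least $E_{s_i}$. Push pairs of the $s_i$ apart, keeping their sum fixed, until all but at most one equal $0$ or $s$. This does not increase $\sum E_{s_i}$ and does not decrease $\sum n_{s_i}$. Since $\sum n_{s_i}\ge n_s+2$, one of the final values is $s$ and another is at least $3$. The total energy is therefore at least $E_s+E_3$. ∎

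Call a self-avoiding path *open* in $\eta$ if it does not have $5R$ consecutive occupied sites. For $p\in\eta$ and $q\notin\eta$, let $\eta^{pq}$ be obtained by moving the particle from $p$ to $q$.

**Lemma 6.2.** *Let $\gamma$ be a self-avoiding path from $p$ to $q$. Then*
$$D_{pq}:=\sum_\eta\Big(\sqrt{\nu(\eta)}-\sqrt{\nu(\eta^{pq})\pi(\eta)/\pi(\eta^{pq})}\Big)^2\le e^{C\beta}|\gamma|\,D(\gamma),$$
*where the sum is over those $\eta$ with $p\in\eta$ and $q\notin\eta$ in which $\gamma$ is open.*

**Proof.** Move the particle along $\gamma$. When it meets a run of occupied sites, shift the run and then the particle one step forward, starting at the far end, and continue with the particle now at the front. This produces $\eta^{pq}$ and uses each bond of $\gamma$ once.

When the bond $b$ is used, the current configuration $\xi$ differs from $\eta\setminus\{p\}$ in at most three sites, all within distance $6R$ of $b$. So $\pi(\eta)\le e^{C\beta}\pi(\xi)c_b(\xi)$, and the pair $(\xi,b)$ arises from at most $e^{C\beta}$ configurations $\eta$. Telescope $\sqrt{\nu/\pi}$ along these moves and apply the Cauchy–Schwarz inequality. ∎

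We use the lemma through a counting inequality. Fix a path for each pair $(p,q)$. Consider a family of moves $\eta\to\eta^{pq}$ along open paths, leading from $\mathcal E$ to $\mathcal E'$, each raising $H$ by at most $h$. Suppose that at least $N$ moves start at each element of $\mathcal E$, and at most $N'$ end at each element of $\mathcal E'$. Minkowski's inequality gives
$$\sqrt{N\nu(\mathcal E)}\le\sqrt{N'e^{\beta h}\nu(\mathcal E')}+\Big(\sum_{p,q}D_{pq}\Big)^{1/2}. \tag{6.4}$$
Shortest paths between sites in or near one cell are always open.

**Lemma 6.3.** *For every law $\nu$:*

*(i) $\nu(x\text{ is humid but not normal})\le e^{C\beta}D(B(x,2R))+e^{-20\Gamma\beta}$.*

*(ii) $\nu((x,y)\text{ is unbalanced})\le e^{C\beta}|x-y|\,D(\gamma_{xy}\cup Z_x\cup Z_y)+\mathrm{SES}$.*

**Proof.** (i) Write $D=D(B(x,2R))$.

*Case 1: $Z_x$ contains liquid.* A dilute cell contains an empty square of any fixed side $K$. Sliding it towards the liquid, we find a square $S$ of side $K$ that contains no liquid and is next to a liquid particle. Let $S'$ be the concentric square of side $K+4\ell_c$.

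We fill $S'$ by adding particles one at a time. Take a connected set of particles that contains this liquid particle and has longer side $\ell_c$. Its circumscribed rectangle can be filled by additions with at least two occupied neighbours, and each of these lowers $H$. Then enlarge the rectangle to $S'$ by rows and columns of length at least $\ell_c$. Each of these can again be filled by additions with two neighbours, except for one addition with a single neighbour when it is initially empty. As $\varepsilon\ell_c>1$, the energy never exceeds its initial value by more than $1$.

Since $H$ is submodular and $H(\eta\cap S)\ge0$, the total change of energy is at most
$$H(S')-H(\eta\cap S')\le-\varepsilon K^2+C\ell_cK\le-30\Gamma$$
for large $K$.

Fix the position of $S$ and the configuration within distance $2$ of $S'$. There are at most $KV$ choices. Let $\mathcal E_i$ be the event that we see this pattern with the first $i$ additions made, and that $Z_x$ has at least $uV/5-i$ free particles at distance more than $3$ from $S'$. Apply (6.4) to the moves of these particles to the next site to be filled, with $N=uV/6$ and $N'=V$. If this site has $d_i$ occupied neighbours, we get
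$$\nu(\mathcal E_i)\lesssim e^{\beta(\Delta-d_i)}\nu(\mathcal E_{i+1})+e^{C\beta}D .$$
The partial sums of $\Delta-d_i$ are at most $1$, and their total is at most $-30\Gamma$. Iterating gives the required bound.

*Case 2: $Z_x$ contains no liquid and $\varrho_x-v_x>\vartheta$.* Call this event $\mathcal E$, and let $i$ be bounded. Let $A$ be a possible small cluster meeting $Z_x$, with $|A|\ge2$. Move its particles, in the order of (6.2), to free vacant sites of $Z_x$. At each step (6.4) applies with $N=V/2$ and $N'=5uV$. By (6.2) and $H(A)\ge E_3$,
$$\nu(\mathcal E^{[i]},\ A\text{ is a cluster})\lesssim e^{-\beta E_3}\nu(\mathcal E^{[i+K]})+e^{C\beta}D .$$
There are at most $KV$ sets $A$, and each element of $\mathcal E^{[i]}$ has at least $cuV$ such clusters. Hence
$$\nu(\mathcal E^{[i]})\lesssim e^{-\beta(\Delta-1)}\nu(\mathcal E^{[i+K]})+e^{C\beta}D .$$
A bounded number of iterations finishes this case.

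(ii) By symmetry and a finite union bound, it suffices to treat the event $\mathcal E$ that the pair is unbalanced and $v_y\le z\le v_x-\vartheta/4$, for a fixed $z$. On $\mathcal E^{[i]}$ with $i\le2\beta^2$, move a free particle of $Z_x$ to a free vacant site of $Z_y$, along a path in $Z_x\cup\gamma_{xy}\cup Z_y$. These paths are open. We may take $h=0$, $N=(z+\vartheta/4-o(1))uV^2$ and $N'=(z+o(1))uV^2$. Thus
$$\sqrt{\nu(\mathcal E^{[i]})}\le(1-c)\sqrt{\nu(\mathcal E^{[i+2]})}+\big(e^{C\beta}|x-y|\,D(\gamma_{xy}\cup Z_x\cup Z_y)\big)^{1/2}.$$
Iterate $\lfloor\beta^2\rfloor$ times. ∎

### 6.3 Model-dependent strategy: main propositions

The next four propositions are the four steps of the introduction. They are proved in Section 8. Put
$$t_i=\lambda^{2i-4\kappa},\qquad L_i=\beta^3\lambda^i .$$

**Proposition 6.4 (Disturbances dissipate).** *Let $0\le k\le\Gamma$ and $\max(R,\lambda^k)\le r\le e^{2\Gamma\beta}$. For every law $\nu$,*
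$$\nu\big(B(z,r)\text{ contains a $k$-disturbed site}\big)\le e^{C\beta}D(B(z,5r))+e^{-10\Gamma\beta}.$$

**Proposition 6.5 (Local equilibrium).** *Let $L=\lambda^m$ with $100\kappa\le m\le\Gamma/2$. Let $\nu$ be a law on the torus such that*
$$\nu(0\text{ is humid},\ 1\le v_0\le2)\ge e^{-3\beta},\qquad\max_bD_b(\nu)\le L^{-2}\lambda^{-100\kappa}.$$
*Then there are $u'\in[u/2,3u]$ and an event $\mathcal G$ with $\nu(\mathcal G)\ge\lambda^{-17\kappa}$ such that the following hold.*

*(a) On $\mathcal G$, the box $B(0,L)$ contains no liquid. In this box $|v_y-1|\le\frac1{10}$ and $|\varrho_y-1|\le\frac1{10}$, where $v$ and $\varrho$ are normalized with $u'$.*

*(b) Let $B\subset B(0,L/2)$ be a box. The law of $\omega_B$ under $\nu(\cdot\mid\mathcal G)$ is within total variation distance $|B|\lambda^{-7\kappa}$ of its law under $\mu_{u'}$, and has relative entropy at most $K\beta|B|\lambda^{-7\kappa}$ with respect to it.*

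**Proposition 6.6 (Birth of a droplet).** *Let $\ell=\lambda^{3\kappa}$. There is an event $\mathcal A$, depending only on the configuration in $B(0,\ell/2)$, such that $\mu_u(\mathcal A)\ge e^{-\beta}/2$ and, for all $\eta\in\mathcal A$,*
$$\mathbb P_\eta\big(B(0,\ell/4)\text{ contains liquid throughout }[t_{3\kappa}/2,\,t_{3\kappa}]\big)\ge e^{-(\Gamma+C')\beta}.$$

**Proposition 6.7 (Survival of the liquid).** *Let $3\kappa\le i\le\Gamma/2$. Let $\nu_0$ be a measure of mass at most one under which $B(0,L_i)$ contains no liquid, and $|v_y-1|\le\frac1{10}$ and $|\varrho_y-1|\le\frac1{10}$ in this box. Suppose that the law of $\omega_{B(0,L_i)}$ has density at most $\exp(\lambda^{-\kappa}t_i)$ with respect to $\mu_u$. Then the following event has SES probability under $\mathbb P_{\nu_0}$:*

> *$B(0,\lambda^i/2)$ contains liquid throughout $[t_i/2,t_i]$, but $B(0,L_i)$ contains none at some time in $[t_i,t_{i+1}]$.*

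Since $u(\beta)$ is an arbitrary sequence of the stated order, Propositions 6.6 and 6.7 hold uniformly over activities in $[u/2,3u]$.

## 7. Proof of the main theorems

### 7.1 Proof of Theorem 4.1

Take $u=\rho$, and suppress the jumps that leave $\mathcal R_{n_c}$. The resulting dynamics is stationary under $\mu_{\mathcal R}$. By Lemma 6.1(a) with $s=2\ell_c-1$, jumps are suppressed at mean rate $\lesssim e^{-\Gamma\beta}$ per bond.

Run the true and the restricted dynamics with the same clocks. By finite speed of propagation, they differ at or next to the origin at time $t$ with probability
$$\lesssim t(t+\beta^2)^2e^{-\Gamma\beta}+\mathrm{SES}.$$
This is $o(\rho)$, uniformly in $t\le e^{(\Gamma/3-1)\beta}$. ∎

### 7.2 Main proposition

**Proposition 7.1.** *For every translation-invariant initial law and every $T\ge e^{(\Gamma/2+C')\beta}$,*
$$\frac1T\int_T^{2T}\nu_t(0\text{ is humid},\ 1\le v_0\le2)\,dt\le3e^{-3\beta}.$$

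**Proof.** Let $m=\lceil\Gamma/4\rceil+m_0$, where $m_0$ depends only on $\kappa$ and is chosen below. Put $L=\lambda^m$, and let $T\ge L^2\lambda^{100\kappa+5}$. Suppose that the inequality fails. By (6.3), the times $t\in[T,2T]$ at which $\nu_t$ satisfies the hypotheses of Proposition 6.5 then form a set of length at least $e^{-3\beta}T$. Fix such a time, with its $u'$ and $\mathcal G$.

Consider a grid of spacing $3\lambda^{3\kappa}$ in $B(0,L/4)$. Call a grid point $x$ *ready* if two conditions hold:

- $\eta_t$ belongs to the translate by $x$ of the event $\mathcal A$ for the activity $u'$;
- for each $3\kappa\le i<m$, the density of $\nu_t(\cdot\mid\mathcal G)$ with respect to $\mu_{u'}$ on $B(x,L_i)$, evaluated at $\eta_t$, is at most $\exp(\lambda^{-\kappa}t_i)$.

The positive part of a log-density has mean at most the relative entropy plus one. So by Proposition 6.5(b) and Markov's inequality, the second condition fails with conditional probability $\lesssim\lambda^{-\kappa}$. By the total variation bound, the first holds with conditional probability at least $e^{-\beta}/2-C\lambda^{-\kappa}$. Hence, given $\mathcal G$, each grid point is ready with probability at least $e^{-\beta}/4$.

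Given $\eta_t$, the birth events of Proposition 6.6 at different ready points are independent up to an SES error. Each has probability at least $p=e^{-(\Gamma+C')\beta}$, and $pL^2\le1$. So at least one occurs with probability at least $p/3$ times the number of ready points.

Apply Proposition 6.7 successively for $i=3\kappa,\dots,m-1$, with $\nu_0$ the restriction of $\nu_t(\cdot\mid\mathcal G)$ to the event that $x$ is ready. The conclusion at step $i$ supplies the liquid needed at step $i+1$, since $L_i\le\lambda^{i+1}/2$. Thus, outside an event of SES probability, any birth at a ready point keeps liquid in $B(0,L)$ until time $t+t_m$.

Let $\mathbf S_t$ be the event that $B(0,L)$ contains no liquid at time $t$, but contains liquid throughout $[t+t_{3\kappa},t+t_m]$. We have shown that
$$\int_T^{2T}\mathbb P(\mathbf S_t)\,dt\ge T\,L^2e^{-(\Gamma+C')\beta},$$
with $C'$ independent of $m_0$.

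On the other hand, $\mathbf S_t$ and $\mathbf S_{t'}$ are disjoint when $t_{3\kappa}\le t'-t\le t_m$. So the integral is at most $2Tt_{3\kappa}/t_m=2T\lambda^{6\kappa}L^{-2}$. Therefore $L^4\le e^{(\Gamma+C')\beta}$, which is false when $m_0$ is large enough. ∎

### 7.3 Proof of Theorem 4.2

Let $\nu=\frac1T\int_T^{2T}\nu_t\,dt$, and let $\alpha$ be the number of free particles in $Z_0$ divided by $V$. We must show that $\nu(\alpha)=o(\rho)$. By (6.3) and convexity, $D:=D(B(0,2R))\le e^{C\beta}/T$. Put $\Delta_0=2-\varepsilon_0$. The event $\alpha\le\rho/\beta$ contributes $o(\rho)$, and four cases remain.

*Case 1: $\alpha\ge e^{-\beta/3}$.* Call this event $\mathcal E$. On $\mathcal E^{[i]}$ with $i$ bounded, move a free particle of $Z_0$ to the right-hand neighbour of another one. In (6.4) take $N=e^{-2\beta/3}V^2/2$, $N'=V^2$ and $h=-1$. This gives
$$\nu(\mathcal E^{[i]})\le4e^{-\beta/3}\nu(\mathcal E^{[i+2]})+e^{C\beta}D .$$
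So $\nu(\mathcal E)\le e^{-3\beta}$ if $C_*$ is large.

*Case 2: $\alpha<e^{-\beta/3}$ and $0$ is not dilute.* By Markov's inequality, the contribution is at most $e^{-\beta/3}e^{\beta/4}\rho\,e^{\beta/20}=o(\rho)$.

*Case 3: $0$ is dilute and $\alpha\ge e^{-\Delta_0\beta}$.* Repeat Case 1 of the proof of Lemma 6.3 with the parameter $\Delta_0$, but simply fill an empty square. Choose its side $K_0$ so that this lowers the energy by at least $30$. The energy rises by at most $2K_0^2$ on the way, and $K_0$ depends only on $\varepsilon_0$. So this event has probability at most $e^{C'\beta}D+e^{-4\beta}\le e^{-3\beta}$ if $C_*$ is large.

*Case 4: $0$ is dilute and $\rho/\beta<\alpha<e^{-\Delta_0\beta}$.* Cover this range by $O(\beta)$ intervals $[u,2u]$. Any sequence of such values $u(\beta)$ has a subsequence along which $-\frac1\beta\log u$ converges to some $\Delta'\in[\Delta_0,\Delta]$. The dynamics does not depend on $\Delta$, and $\Gamma(\Delta')\le\Gamma(\Delta)$. So Proposition 7.1, applied with $\Delta'$, shows that each interval has probability at most $3e^{-3\beta}$. Their total contribution is $o(\rho)$. ∎

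## 8. Proof of the main propositions

### 8.1 Proof of Proposition 6.4

For a box $B$ define
$$\Psi(B)=\sum_{x\in B}\mathbf 1\{x\text{ is humid but not normal}\}+\sum_{x\ne y\in B}\frac{\mathbf 1\{(x,y)\text{ is unbalanced}\}}{|x-y|^4}.$$
A given bond lies in $\gamma_{xy}\cup Z_x\cup Z_y$ for at most $CVn^3$ pairs with $n\le|x-y|\le2n$. Summing Lemma 6.3 over dyadic $n$ gives
$$\nu\big(\Psi(B(z,3r))\big)\le e^{C\beta}D(B(z,5r))+e^{-15\Gamma\beta}.$$
By Markov's inequality, it remains to prove the following deterministic statement.

> Let $x$ be humid with $\frac14+2\cdot3^k\vartheta\le v_x\le4-2\cdot3^k\vartheta$, and suppose $\Psi(B(x,2\lambda^k))<\lambda^{-4}$. Then every $y\in B(x,\lambda^k)$ is normal and satisfies $|v_y-v_x|\le3^k\vartheta$.

The hypothesis implies that every humid site of $B(x,2\lambda^k)$ is normal. For $k=0$ this proves the statement, because $v$ and $\varrho$ change by $o(1)$ in one step.

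Assume the statement for $k$, and suppose it fails for $k+1$. Let $y$ be a violating site closest to $x$, at distance $n\ge1$. The statement for $k$ applies at every site of $B(x,n-1)$. Hence all sites of $B(x,n-1+\lambda^k)$ are normal, and therefore $|v_y-v_x|>3^{k+1}\vartheta$.

Choose $y'\in B(x,n-1)$ at distance $1$ from $y$. The values of $v$ on $B(x,\lambda^k)$ and on $B(y',\lambda^k)$ differ by at least $3^k\vartheta-o(1)$. So all pairs from these two boxes are unbalanced. They contribute at least $(2\lambda^k)^4(2\lambda^{k+1})^{-4}=\lambda^{-4}$ to $\Psi(B(x,2\lambda^{k+1}))$, a contradiction. ∎

### 8.2 Proof of Proposition 6.5

**Step 1: choice of $u'$ and $\mathcal G$.** Put $Q=B(0,L)$, $Q^*=Q+(3L,0)$ and $\delta=\lambda^{-8\kappa}$. We use $Q^*$ to measure the activity. Let $N_1$ and $N_0$ be the numbers of free particles and of free vacant sites in $Q^*$.

Let $\mathcal C$ be the event that no site of $Q$ is $(m+1)$-disturbed. By Proposition 6.4, $\nu(\mathcal C^c)\le\delta^4$. Split the event $\mathcal C\cap\{0\text{ is humid},\,1\le v_0\le2\}$ according to the intervals of length $\delta$ that contain $N_1/(u|Q^*|)$ and $N_0/|Q^*|$. One part $\mathcal E$ has $\nu(\mathcal E)\ge e^{-4\beta}\delta^2$. Let $u'$ be a value of $N_1/N_0$ on $\mathcal E$.

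Choose $i\le2\delta^{-4}$ with $\nu(\mathcal E^{[i+2]}\setminus\mathcal E^{[i]})\le\delta^4$, and set $\mathcal G=\mathcal E^{[i]}\cap\mathcal C$. Since $m\ge100\kappa$, changing $i$ sites alters $N_1$ and $N_0$ by a relative amount less than $\delta$, and leaves the cell of some site of $Q$ untouched. On $\mathcal G$ that site is humid and not $(m+1)$-disturbed. So $B(0,5L)$ contains no liquid, and in this box $v$ and $\varrho$ are within $3\vartheta_0$ of $u'/u$. This proves (a).

**Step 2: adding one particle.** Fix $y\in B(0,L-1)$. Consider the moves $\eta\to\eta^{py}$ of a free particle $p\in Q^*$ to $y$ for which at least one of $\eta,\eta^{py}$ lies in $\mathcal G$. The paths $\gamma_{py}$ are open. Lemma 6.2 and the Cauchy–Schwarz inequality give
$$\sum_{\eta,p}\big|e^{\beta d(y,\eta)}\nu(\eta)-\nu(\eta^{py})\big|\le e^{C\beta}|Q^*|\lambda^{-50\kappa}\le|Q^*|\delta^4 .$$
If only one of the two configurations lies in $\mathcal G$, the other lies in $(\mathcal E^{[i+2]}\setminus\mathcal E^{[i]})\cup\mathcal C^c$, a set of measure at most $2\delta^4$.

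Each $\eta\in\mathcal G$ with $y\notin\eta$ starts $N_1$ moves, and each element of $\mathcal G$ containing $y$ ends $N_0$ moves. Let $\bar\nu$ be the marginal of $\nu(\cdot\mid\mathcal G)$ on $Q$. Summing over the configuration outside $Q$ and dividing by $|Q^*|\nu(\mathcal G)$, we obtain
$$\sum_{\xi\not\ni y}\big|u'e^{\beta d(y,\xi)}\bar\nu(\xi)-\bar\nu(\xi\cup\{y\})\big|\le e^{C\beta}\delta. \tag{8.1}$$

**Step 3: comparison with $\mu_{u'}$.** In this step $\pi$ is defined with $u'$. Build a small cluster $A$ in the reverse of the order in (6.2), and telescope (8.1). By (6.2), each error is multiplied by a factor $\lesssim e^{\beta}$. So
$$\sum_\xi|\pi(A)\bar\nu(\xi)-\bar\nu(\xi\cup A)|\le e^{C\beta}\delta,$$
where $\xi$ runs over the configurations that neither meet nor touch $A$. Since there is no liquid, it follows that, away from the boundary of $Q$, the conditional law of $\omega_x$ given the other variables differs from that under $\mu_{u'}$ by at most $e^{C\beta}\delta$ in mean.

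Couple optimally the heat-bath dynamics of the two laws of $\omega_{B(0,L-K)}$, and take a stationary coupling of these laws. Away from the boundary, the disagreement probabilities satisfy
$$p_x\le e^{C\beta}\delta+\tfrac12\max_{|y-x|\le K}p_y .$$
Hence $p_x\le\lambda^{-7\kappa}$ on $B(0,L/2)$. This gives the total variation bound.

By Fano's inequality, the Shannon entropies of the two laws of $\omega_B$ differ by at most $K\beta|B|\lambda^{-7\kappa}$. Adding or removing one admissible cluster changes $\log\mu_{u'}(\omega_B)$ by at most $K\beta$. So the two expectations of this function differ by at most the same amount. Together these give the entropy bound. ∎

### 8.3 Proof of Proposition 6.6

We need the following lemma, which is proved in Appendix A. Put $s_0=100\kappa$.

**Lemma 8.1.** *Let $e^{3\beta/2}\le\tau\le1/u$, $s_0\le s<3\ell_c$ and $l=n_{s+1}-n_s$. For the dynamics on $\mathbb Z^2$ started from $A_{s+1}$ alone, there is an event $\mathbf V$ with $\mathbb P(\mathbf V)\gtrsim(\tau e^{-2\beta})^{l-1}$ and the following properties.*

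- *On $\mathbf V$, there are at most $K\tau$ jumps up to time $\tau$, and all particles stay in $B(0,\beta\sqrt\tau)$.*
- *On $\mathbf V$, the configuration at time $\tau$ consists of $A_s$ and $l$ free particles.*
- *Given $\mathbf V$, these free particles occupy any prescribed sites with probability at most $K\tau^{-l}$.*

*The same holds with $(A_{s+1},A_s,l)$ replaced by $(A_{s_0},\emptyset,n_{s_0})$, and with $\mathbb P(\mathbf V)\ge e^{-C'\beta}$.*

**Step 1: reduction.** Work in the closed box $B=B(0,\ell)$. Let $\Xi=\pi(\mathcal V)$, and let $\mu^B=\pi/\Xi$ on $\mathcal V$. By (M), $\mu^B$ and $\mu_u$ agree on $B(0,\ell/2)$ up to an SES error. By finite speed of propagation, the probability of the birth event depends, up to an SES error, only on the initial configuration in $B(0,\ell/2)$.

It therefore suffices to prove the following. For every $\mathcal N\subset\mathcal V$ with $\mu^B(\mathcal N)\ge1-e^{-\beta}$, the birth event has probability at least $e^{-(\Gamma+C')\beta}$ under the initial measure $\mathbf 1_{\mathcal N}\mu^B$. Indeed, the configurations from which birth is less likely than this then have measure less than $1-e^{-\beta}$.

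Put $\sigma=e^{-3\beta}$ and
$$f=e^{-\beta^2}+\int_0^\infty\sigma e^{-\sigma t}P_t\mathbf 1_{\mathcal N}\,dt .$$
Then $P_\tau f\le e^{\sigma\tau}f$ for all $\tau$. By reversibility, $(f-e^{-\beta^2})\pi/\Xi$ is the distribution at an independent exponential time of mean $1/\sigma$. By Lemma 6.1(b), the process started from $\mu^B$ creates liquid before this time with probability less than $e^{-\beta}$. Hence
$$\mu^B(f<\tfrac12)\le5e^{-\beta}. \tag{8.2}$$

**Step 2: a lower bound on $f$ in the presence of a droplet.** Let $B'=B(0,\ell/10)$. Define $\mu_s$ by inserting $A_s+y$, with $y$ uniform in $B'$, into a sample of $\mu^B$. We discard the outcomes, of probability at most $Ku$, in which the inserted set meets or touches another particle. Put
$$g_s=C'+\sum_{j=s_0}^{s-1}(\Gamma_j-\Gamma_{j+1})_+ .$$
We claim that for $s_0\le s\le3\ell_c$ and every $\delta>0$ there is $\delta'>0$ with
$$\mu_s\big(f<e^{-(g_s+\delta)\beta}\big)\le e^{-\delta'\beta}. \tag{8.3}$$

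To pass from $s$ to $s+1$, let $\theta=e^{-\alpha\beta}$ with $\alpha>0$ small, and put $\tau=\theta/u$. Run two independent processes up to time $\tau$: a gas started from $\mu^B$, and a droplet started from $A_{s+1}+y$ and conditioned on the translate of $\mathbf V$. Keep only the outcomes in which

- the gas creates no liquid, and lies in $\mathcal R_{n_s+1}$ at times $0$ and $\tau$;
- the two processes stay at distance at least $3$ from each other;
- the gas has no particle in $B(y,\beta\sqrt\tau)$ at time $\tau$.

The gas killed when liquid appears has law at most $\mu^B$ at all times, so it occupies a given site with probability at most $Ku$. With Lemma 6.1(b) and (6.1), this shows that we discard a mass of at most $K\beta^2\theta$.

Let $\Pi(\xi,\xi')$ be the resulting distribution of the union of the two processes at times $0$ and $\tau$. Its first marginal is at most $\mu_{s+1}$. On the outcomes kept, the union evolves as the true dynamics, so
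$$\Pi(\xi,\xi')\le\mu_{s+1}(\xi)P_\tau(\xi,\xi')/\mathbb P(\mathbf V). \tag{8.4}$$
The second marginal is at most $K\theta^{-l}\mu_s$. Indeed, $y$ and $\xi'$ identify the $l$ emitted particles, their positions have probability at most $K\tau^{-l}$, and adding them to the gas multiplies its $\mu^B$-weight by $u^l$.

Let $\mathcal W=\mathcal R_{n_{s+1}+1}\setminus\mathcal R_{n_s+1}$. On the support of $\Pi$ we have $\xi\in\mathcal W$, $\xi'\notin\mathcal W$, and
$$\pi(\xi)=\Xi\,|B'|\,\pi(A_{s+1})\,\mu_{s+1}(\xi). \tag{8.5}$$
By (6.1), a liquid cluster with at most $n_{3\ell_c}+1$ particles has energy at least $\ell_c/5$. So $\pi(\mathcal R_{n_j+1})\le2\Xi$ for $j\le3\ell_c$. Using Lemma 6.1(a), we obtain
$$\mathrm{Fl}(\mathcal W)\lesssim\Xi|B|e^{-\beta\min(\Gamma_s,\Gamma_{s+1})},\qquad\sigma\pi(\mathcal W)\lesssim\Xi|B|e^{-\beta(3+E_{s+1})}\le\Xi|B|e^{-\beta\Gamma_{s+1}} .$$
Since $E_{s+1}=E_s+1-\varepsilon l$, Lemma 8.1 gives $\pi(A_{s+1})\mathbb P(\mathbf V)\gtrsim\theta^l\,\tau e^{-\beta\Gamma_s}$. Now (8.4), (8.5) and Proposition 3.1 yield
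$$\sum_{\xi,\xi'}\Pi(\xi,\xi')\frac{f(\xi')}{f(\xi)}\lesssim\theta^{-l}e^{\beta(\Gamma_s-\Gamma_{s+1})_+}.$$
By Markov's inequality, $f(\xi)\ge\theta^{l+1}e^{-\beta(\Gamma_s-\Gamma_{s+1})_+}f(\xi')$ outside a set of $\Pi$-mass $\lesssim\theta$. Apply (8.3) for $s$, with $\delta/2$, to $\xi'$. Its exceptional set has $\Pi$-mass at most $K\theta^{-l}e^{-\delta'\beta}$. Taking $(l+1)\alpha<\min(\delta,\delta')/2$ proves (8.3) for $s+1$.

For $s=s_0$, use the same construction with the last part of Lemma 8.1, omitting the condition on $\mathcal R_{n_s+1}$. The second marginal is now at most $K\theta^{-n_{s_0}}\mu^B$. From (8.4) and $P_\tau f\le2f$ we get $\sum\Pi(\xi,\xi')f(\xi')/f(\xi)\le2e^{C'\beta}$. With (8.2), this starts the induction.

**Step 3: conclusion.** Take $s=3\ell_c$, so that $g_s=C'+\Gamma-\Gamma_s$. By (8.3) and the identity (8.5) for $\mu_s$, the distribution at the exponential time is at least $e^{-(\Gamma+C')\beta}\mu_s$ outside a set of $\mu_s$-measure $o(1)$. The exponential time exceeds $t_{3\kappa}/2$ with SES probability.

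It remains to show that, starting from $\mu_s$, the box $B(0,\ell/4)$ contains liquid throughout $[0,t_{3\kappa}]$ with probability $1-o(1)$. By stationarity of $\pi$, the probability of entering $\mathcal R_{n_c}$ in this period is at most
$$\frac{t_{3\kappa}\,\mathrm{Fl}(\mathcal R_{n_c})}{\Xi|B'|\pi(A_s)}\lesssim t_{3\kappa}\,e^{-\beta(\Gamma-E_s)},$$
which tends to zero by (6.1). Configurations outside $\mathcal R_{n_c}$ contain liquid.

Finally, outside $B(0,\ell/5)$ the process agrees with high probability with the process without the inserted droplet. By Lemma 6.1(b), that process creates no liquid with high probability. So the liquid lies in $B(0,\ell/4)$. ∎

### 8.4 Proof of Proposition 6.7

Write $\ell=\lambda^i$. Once the box is free of liquid, it remains so for a time $c/L_i^2$ with probability at least $\frac12$. It therefore suffices to fix $t_*\in[t_i,2t_{i+1}]$ and prove that the constraint
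$$\mathbf S=\{B(0,\ell/2)\text{ contains liquid throughout }[t_i/2,t_i],\ \ B(0,L_i)\text{ contains none at time }t_*\}$$
has probability less than $e^{-\beta^2}$. Suppose not. From now on $\nu_t$, $j_t$ and $\mathcal L$ refer to the process conditioned on $\mathbf S$. By Proposition 3.2, $\int_0^{t_*}\mathcal L\le\beta^2$.

**The local free energy.** Extend $\omega_x$ by a second component, the indicator that $x$ holds a liquid particle. Then $\omega$ determines $\eta$. Let $\hat\mu$ be the product of $\mu_u$ for the first components and the Bernoulli measure of density $e^{-\beta^2}$ for the second. On the images of true configurations, $\hat\mu$ is proportional to $\pi e^{-W}$, where $W=\sum_xW_x$ and
$$W_x=\mathbf 1\{x\text{ is liquid}\}\Big(\log(e^{\beta^2}-1)+\log u+\tfrac\beta2d(x,\eta)\Big)\in[0,2\beta^2].$$

Let $N_b$ be a neighbourhood of the bond $b$, of radius $K$. For large $K$, the exchange along $b$ changes $\omega$ only well inside $N_b$. Moreover, $\omega_{N_b}$ then determines the rate, the new configuration $\omega^b$, and the changes of $W$ and of $\log\hat\mu$.

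Let $h(S)$ be the relative entropy of the law of $\omega_S$ under $\nu_t$ with respect to $\hat\mu$. For $B_n=B(0,n)$, define

- $h_n=h(B_n)$ and $F_n=h_n-\sum_{x\in B_n}\nu_t(W_x)$;
- $M_n$, the mean number of liquid particles in $B_n$;
- $D_n$, the sum of $D_b$ over the bonds with $N_b\subset B_n$, computed from the law of $\omega_{B_n}$.

Let $\mathcal H,\mathcal F,\mathcal M,\mathcal D$ be the sums of $h_n,F_n,M_n,D_n$ over $0\le n\le\beta^2\ell$, with weights $p_n=\ell^{-1}e^{-n/\ell}$. Then $\mathcal H\le\mathcal F+2\beta^2\mathcal M$. For each of the nondecreasing sequences $G_n=h_n,M_n,D_n$, extended by zero to $n<0$, we have
$$\sum p_n(G_{n+K}-G_{n-K})\le\frac K\ell\sum p_nG_n+\mathrm{SES},\qquad\sum p_nG_{n+20\ell}\le C\sum p_nG_n+\mathrm{SES}. \tag{8.6}$$

The first lemma says that free energy enters the box only on the diffusive time scale.

**Lemma 8.2.** $\ \dot{\mathcal F}\le-\mathcal D+\beta^{13}\ell^{-2}(\mathcal H+\mathcal M)+K\mathcal L+\mathrm{SES}$.

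The second says that liquid cannot spread without dissipating free energy.

**Lemma 8.3.** *There is a function $\Phi(t)\ge0$ with $\Phi(0)=0$ such that*
$$\dot\Phi\le e^{C\beta}(\mathcal D+\mathcal L+1),\qquad\mathcal M\le4\Phi+e^{C\beta}\mathcal D+1, \tag{8.7}$$
$$\nu_t\big(B(0,\ell/2)\text{ contains liquid}\big)\le e^{C\beta}\mathcal D+C\ell^{-2}\Phi+o(1). \tag{8.8}$$

**End of the proof of Proposition 6.7.** Let $I=\int_0^{t_*}\mathcal D\,dt$. By (8.7),
$$\sup\Phi\le e^{C\beta}(I+t_i),\qquad\int_0^{t_*}\mathcal M\,dt\le e^{C\beta}t_i(I+t_i).$$
The initial law of the conditioned process is at most $e^{\beta^2}$ times the given initial measure, so $\mathcal F(0)\le2\lambda^{-\kappa}t_i+C\beta^2$. At time $t_*$ there is no liquid, so $\mathcal F(t_*)=\mathcal H(t_*)\ge0$.

Since $\beta^{13}t_*/\ell^2\to0$, Lemma 8.2 and Gronwall's inequality give
$$\tfrac12I\le2\lambda^{-\kappa}t_i+e^{C\beta}\lambda^{-4\kappa}(I+t_i)+K\beta^2 .$$
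As $t_i\ge\lambda^{2\kappa}$ and $\kappa$ is large, it follows that $I\le C\lambda^{-\kappa}t_i$. But the left side of (8.8) equals $1$ on $[t_i/2,t_i]$. Integrating (8.8) over this interval gives $t_i\le e^{C\beta}\lambda^{-\kappa}t_i$, a contradiction. ∎

**Proof of Lemma 8.2.** Fix $B=B_n$ and a bond $b$. For a configuration $\omega$ on $B\cup N_b$, let $j$ be the marginal of the flux $j_t$ from $\omega$ to $\omega^b$, and put
$$a=\nu_t(\omega)c_b(\omega),\qquad\tilde a=\nu_t(\omega_B)\,\hat\mu(\omega_{N_b\setminus B}\mid\omega_B)\,c_b(\omega).$$
Primes denote the same quantities at $\omega^b$. Let $\mathcal L_b$ be the part of $\mathcal L$ that comes from $b$. By convexity, $\sum_\omega\psi(j|a)\le\mathcal L_b$. Reversibility of $\pi$ gives
$$\dot F_n=\frac12\sum_b\sum_\omega(j-j')(z+w),\qquad z=\log\frac{\tilde a'}{\tilde a},\qquad w=\sum_{x\notin B}\big(W_x(\omega^b)-W_x(\omega)\big).$$
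Terms with $\tilde a\tilde a'=0$ have $j=j'=0$ and are omitted. Bonds with $N_b\cap B=\emptyset$ have $z+w=0$.

*Interior bonds.* If $N_b\subset B$, then $\tilde a=a$ and $w=0$. By (3.1) with $g=z/2$, the contribution of $b$ is
$$\sum_\omega jz\le2\mathcal L_b+2\sum_\omega\big(\sqrt{aa'}-a\big)=2\mathcal L_b-2D_b .$$

*Boundary bonds.* These are the bonds for which $N_b$ meets both $B$ and its complement. Put
$$X=|\sqrt j-\sqrt a|+|\sqrt a-\sqrt{a'}|+|\sqrt{a'}-\sqrt{j'}|,\qquad Y=|\sqrt a-\sqrt{\tilde a}|+|\sqrt{a'}-\sqrt{\tilde a'}| .$$
By (3.1), with $D_b$ computed on $B\cup N_b$,
$$\sum_\omega X^2\le C(\mathcal L_b+D_b),\qquad\sum_\omega Y^2\le C\big(h(B\cup N_b)-h(B)\big). \tag{8.9}$$
We bound $(j-j')z$, and by symmetry we may assume $z\ge0$.

Suppose first that $z>\beta^3$. Admissible patterns on $N_b$ have conditional $\hat\mu$-probability at least $e^{-K\beta^2}$, so $a\le e^{K\beta^2}\tilde a$. Therefore
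$$(j-j')z\le2\psi(j|a)+2ae^{z/2}\le2\psi(j|a)+2e^{K\beta^2-\beta^3/2}\,\tilde a' .$$
Suppose next that $0\le z\le\beta^3$. We have $j-j'\le2X\sqrt j$ and $\sqrt j\le\sqrt{\tilde a}+X+Y$. Also $z\sqrt{\tilde a}\le2(\sqrt{\tilde a'}-\sqrt{\tilde a})\le2(X+Y)$. Therefore
$$(j-j')z\le C\beta^3X(X+Y).$$

For the term in $w$, we have $|w|\le K\beta^2$, and $w=0$ unless $\omega$ or $\omega^b$ has liquid in $N_b$. Moreover $|j-j'|\le2X\big(X+\sqrt{\min(a,a')}\big)$. Combining these bounds with (8.9), for every $A\ge1$ a boundary bond contributes at most
$$K\beta^3A(\mathcal L_b+D_b)+\frac{K\beta^3}A\Big(h(B\cup N_b)-h(B)+\nu_t(N_b\text{ contains liquid})\Big)+\mathrm{SES}. \tag{8.10}$$

*Summation.* Over the boundary bonds, the terms $D_b$ add up to at most $D_{n+K}-D_n$, because taking marginals decreases the dissipation. The liquid probabilities add up to at most $K(M_{n+K}-M_{n-K})$.

For the entropy terms, split the boundary bonds into at most $K\beta^6$ classes, such that the sets $N_b$ in one class are at mutual distance at least $\beta^3$. By (M) and the lower bound $e^{-K\beta^2}$, conditioning also on other sets of the class changes $\hat\mu(\omega_{N_b}\mid\omega_B)$ by a factor $1+\mathrm{SES}$. Further conditioning can only decrease the Shannon entropy under $\nu_t$. So the chain rule gives
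$$\sum_{b\text{ in a class}}\big(h(B\cup N_b)-h(B)\big)\le h_{n+K}-h_n+\mathrm{SES}.$$

Now sum over $n$ with the weights $p_n$, and use (8.6). Each bond is a boundary bond for at most $K$ values of $n$. We obtain
$$\dot{\mathcal F}\le-2\mathcal D+C\mathcal L+\frac{K\beta^3A}\ell(\mathcal L+\mathcal D)+\frac{K\beta^9}{A\ell}(\mathcal H+\mathcal M)+\mathrm{SES}.$$
Take $A=\ell/(K\beta^3)$. ∎

**Proof of Lemma 8.3.** We count the sites around which the density is abnormal at some scale. Put $q_x^{-1}=v_x$. For $0\le k\le i$, let $q_x^k$ be the average of $\varrho_y$ over $y\in B(x,\lambda^k)$. Define
$$m_x=\max_{-1\le k\le i}\big(|q_x^k-1|+3\vartheta_0(k+1)\big),\qquad\phi_x=\big(\min(m_x,\tfrac12)-\tfrac14\big)_+,$$
$$\Phi_n=\sum_{x\in B_n}\phi_x,\qquad\Phi=\sum_np_n\,\nu_t(\Phi_n).$$
The hypothesis on the initial measure gives $m_x<\frac14$ at time $0$, so $\Phi(0)=0$.

If $m_x\ge\frac12$, then $\phi_x=\frac14$. If $m_x\le\frac12+o(1)$, then $x$ is humid and $v_x\in[\frac13,3]$. So a liquid site either has $\phi_x=\frac14$ or is $0$-disturbed. With Proposition 6.4 and (8.6), this gives the second inequality in (8.7).

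Similarly, if $B(0,\ell/2)$ contains liquid, then either $\phi_x=\frac14$ throughout this box, or the box contains an $i$-disturbed site. This gives (8.8).

It remains to bound $\dot\Phi$. Suppose that the exchange along $b$ changes $\phi_x$. Each $q^k_x$ changes by $o(1)$, so $m_x\le\frac12+o(1)$. The change of $\phi_x$ is at most the change of $q_x^k$, for some index $k$ that attains the maximum up to $o(1)$.

If $k<i$, then $x$ must be $(k+1)$-disturbed. Otherwise $q^k_x$ and $q^{k+1}_x$ would both be within $\vartheta_0$ of $v_x$, and the term with index $k+1$ would exceed the term with index $k$ by at least $\vartheta_0$.

One exchange alters $q_x^k$ only for $x$ within distance $r_k=\lambda^{k+1}+2R$ of $b$, and these changes add up in absolute value to at most $C\lambda^{-k}/u$. Hence
$$|\Phi_n(\eta^b)-\Phi_n(\eta)|\le\frac Cu\Big(\frac1\ell+\sum_{k=-1}^{i-1}\lambda^{-k}\,\mathbf 1\{B(b,r_k)\text{ contains a $(k+1)$-disturbed site}\}\Big),$$
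and the left side vanishes unless $b\subset B_{n+2\ell}$.

Square this bound, sum over $b$, and apply Proposition 6.4. A given bond lies in at most $e^{C\beta}\lambda^{2k}$ of the boxes $B(b,5r_k)$, which cancels the factor $\lambda^{-2k}$. Therefore
$$\sum_b\nu_t\big(|\Phi_n(\eta^b)-\Phi_n(\eta)|^2\big)\le e^{C\beta}(D_{n+20\ell}+1).$$

Finally, define $j$, $a$ and $X$ as in the previous proof, on the box $B_{n+20\ell}$. We have $|j-j'|\le2X(X+\sqrt a)$, and the jumps of $\Phi_n$ are at most $e^{C\beta}$. So (8.9) and the Cauchy–Schwarz inequality give
$$\frac d{dt}\nu_t(\Phi_n)\le e^{C\beta}(D_{n+20\ell}+\mathcal L+1).$$
Summing with the weights $p_n$ and using (8.6) proves the first inequality in (8.7). ∎

## Appendix A. Proof of Lemma 8.1

**Emission of the row.** Write $A_{s+1}$ as $A_s$ together with a row of length $l$. Let $A^k$ consist of $A_s$ and the first $k$ particles of this row. For $k\ge2$, let $\mathcal C_k$ be the set of configurations reachable from $A^k$ without exceeding the energy $H(A^k)+1$.

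By the bound $m\le n_s$ of Section 6.1, $A^k$ has minimal energy for its number of particles. By the same bound, a configuration with this number of particles, one of them free, has energy at least $H(A^k)+2$. The first particle to leave the rectangle $A_{s+1}$ would be free. So all elements of $\mathcal C_k$ lie inside this rectangle, and $|\mathcal C_k|\le K$.

By reversibility, the dynamics restricted to $\mathcal C_k$ satisfies $P_t(A^k,A^k)\ge c$ and $P_t(A^k,\xi)\le\pi(\xi)/\pi(A^k)$ for all $t$. The second bound shows that exits from $\mathcal C_k$ occur at mean rate at most $Ke^{-2\beta}=o(1/\tau)$.

Put $\tau'=\tau/(10l)$. It follows that, with probability at least $c\tau e^{-2\beta}$, the first exit occurs during $[\tau',2\tau']$ and detaches the last particle of the row from $A^k$. With probability at least $c$, this particle then moves to distance $3$ from the rectangle in unit time, while nothing else moves. We repeat this for $k=l,\dots,2$.

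For $k=1$, the protuberance moves along its side at rate one, and all other moves have rate at most $e^{-\beta}$. So with probability at least $c$, the first other move is its detachment, at a time in $[e^\beta,2e^\beta]$. We move it to distance $3$ in the same way. After that, $A_s$ does not move before time $\tau$, with probability $1-o(1)$.

**Separation of the emitted particles.** These particles perform independent random walks, independent of the droplet, as long as they stay at distance at least $3$ from the rectangle and from each other. Fix the emission times, which are at least $e^\beta$ apart. We claim that, with probability $e^{-o(\beta)}$, the walks stay separated up to time $\tau/2$, and all distances are then at least $\sqrt\tau/\beta$. Sharper estimates of this kind are in [12].

Fix a small $\delta>0$. A newly emitted walk stays in a half-plane away from the rectangle for a time $e^{2\delta\beta}$, and ends at distance at least $e^{\delta\beta}$, with probability at least $ce^{-\delta\beta}$. If the earlier walks are at distances at least $e^{\beta/3}$ from the rectangle and from each other, they do not interfere.

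A planar walk started at distance at least $r$ from a fixed finite set hits it before time $t\ge r^2$ with probability at most $K(1+\log(t/r^2))/\log r$. Cut the time until the next emission, or until $\tau/2$, into a bounded number of increasing periods. Choose them so that each is at most $e^{\delta'\beta}$ times the previous one, and the last covers at least half of the time.

If $\delta'/\delta$ is small, the hitting estimate applies to the walks and to their differences. It shows that, in each period of length $t$, with probability at least $\frac12$ the walks stay separated and all distances end up at least $\sqrt t/\beta$. In particular they are at least $e^{\beta/3}$ at the next emission. As $\delta$ is arbitrary, the claim follows.

The same hitting estimate keeps the walks separated during $[\tau/2,\tau]$ with probability $1-o(1)$. The local limit theorem on this interval gives the bound $K\tau^{-l}$. The restrictions on the range and on the number of jumps fail with SES probability.

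**Complete dissolution of $A_{s_0}$.** Move its particles into disjoint sectors in unit time. This has probability at least $e^{-C'\beta}$. Keeping each particle in its sector up to time $\tau/2$, and ending at mutual distances of order $\sqrt\tau$, costs a power of $\tau$ that depends only on $s_0$. Conclude as above. ∎

## References

[1] S. Baldassarri, F. R. Nardi, Critical droplets and sharp asymptotics for Kawasaki dynamics with weakly anisotropic interactions. Extended version, arXiv:2108.02017.

[2] S. Baldassarri, A. Gaudillière, F. den Hollander, F. R. Nardi, E. Olivieri, E. Scoppola, Droplet dynamics in a two-dimensional rarefied gas under Kawasaki dynamics, *Stochastic Process. Appl.* 177 (2024), 104460.

[3] S. Baldassarri, A. Gaudillière, F. den Hollander, F. R. Nardi, E. Olivieri, E. Scoppola, Homogeneous nucleation for two-dimensional Kawasaki dynamics, arXiv:2406.02099.

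[4] J. Bourgain, H.-M. Nguyen, A new characterization of Sobolev spaces, *C. R. Math. Acad. Sci. Paris* 343 (2006).

[5] A. Bovier, F. den Hollander, F. R. Nardi, Sharp asymptotics for Kawasaki dynamics on a finite box with open boundary, *Probab. Theory Related Fields* 135 (2006).

[6] A. Bovier, F. den Hollander, C. Spitoni, Homogeneous nucleation for Glauber and Kawasaki dynamics in large volumes at low temperatures, *Ann. Probab.* 38 (2010).

[7] N. Cancrini, F. Martinelli, On the spectral gap of Kawasaki dynamics under a mixing condition revisited, *J. Math. Phys.* 41 (2000).

[8] R. Cerf, F. Manzo, Nucleation and growth for the Ising model in $d$ dimensions at very low temperatures, *Ann. Probab.* 41 (2013).

[9] P. Dehghanpour, R. H. Schonmann, Metropolis dynamics relaxation via nucleation and growth, *Comm. Math. Phys.* 188 (1997).

[10] M. D. Donsker, S. R. S. Varadhan, Asymptotic evaluation of certain Markov process expectations for large time I, *Comm. Pure Appl. Math.* 28 (1975).

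[11] Y. Farjoun, J. C. Neu, Exhaustion of nucleation in a closed system, arXiv:cond-mat/0702372.

[12] A. Gaudillière, Collision probability for random trajectories in two dimensions, *Stochastic Process. Appl.* 119 (2009).

[13] A. Gaudillière, F. den Hollander, F. R. Nardi, E. Olivieri, E. Scoppola, Ideal gas approximation for a two-dimensional rarefied gas under Kawasaki dynamics, *Stochastic Process. Appl.* 119 (2009).

[14] H.-O. Georgii, *Gibbs Measures and Phase Transitions*, de Gruyter, 1988.

[15] M. Z. Guo, G. C. Papanicolaou, S. R. S. Varadhan, Nonlinear diffusion limit for a system with nearest neighbor interactions, *Comm. Math. Phys.* 118 (1988).

[16] F. den Hollander, E. Olivieri, E. Scoppola, Metastability and nucleation for conservative dynamics, *J. Math. Phys.* 41 (2000).

[17] R. A. Holley, D. W. Stroock, In one and two dimensions, every stationary measure for a stochastic Ising model is a Gibbs state, *Comm. Math. Phys.* 55 (1977).

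[18] E. Janvresse, C. Landim, J. Quastel, H.-T. Yau, Relaxation to equilibrium of conservative dynamics I: zero-range processes, *Ann. Probab.* 27 (1999).

[19] F. R. Nardi, E. Olivieri, E. Scoppola, Anisotropy effects in nucleation for conservative dynamics, *J. Stat. Phys.* 119 (2005).

[20] R. H. Schonmann, S. B. Shlosman, Wulff droplets and the metastable relaxation of kinetic Ising models, *Comm. Math. Phys.* 194 (1998).
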